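\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tors}{\mathrm{tors}}

\newtheorem{ithm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{iex}[ithm]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Homotheties and Kummer theory of elliptic curves:
bounds depending only on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

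\begin{document}

\begin{abstract}
We prove that the scalars in the $p$-adic Galois image of an elliptic curve
over a number field of degree $d$ have index in $\Z_p^\times$ bounded in terms
of $d$ alone. This strengthens both Merel's uniform boundedness theorem and,
in dimension one, Serre's theorem on homotheties. We deduce bounds depending
only on $d$ for the exponent of $H^1(\Gal(K(E_\tors)/K),E_\tors)$ and, for
non-CM curves, for the failure of maximality of Kummer extensions. These extend
theorems of Lombardo and Tronto from $\Q$ to all number fields. All results are
unconditional.
\end{abstract}

\maketitle

\section{Introduction}

In 1965, Lang reduced the Manin--Mumford conjecture to the hypothesis that many
Galois automorphisms act on the torsion of an abelian variety as homotheties,
that is, as scalars \cite{Lang}. Let $A$ be an abelian variety over a number
field $K$, and let $G_p$ be the image of $\Gal_K$ in $\GL(T_pA)$. Bogomolov
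proved that $G_p\cap\Z_p^\times$ is open in $\Z_p^\times$ \cite{Bogomolov}.
Serre then found an integer $c$, independent of $p$, such that $G_p$ contains
the $c$-th power of every element of $\Z_p^\times$; see \cite{Wintenberger}.
Following \cite{GM}, we call the least such $c$ the \emph{Serre constant}
of $A/K$.

The Serre constant bounds the torsion of $A(K)$, since a rational point of
order $p^n$ forces every scalar in $G_p$ to be $1$ modulo $p^n$. For elliptic
curves, Merel showed that the torsion is bounded in terms of $[K:\Q]$
\cite{Merel}. The purpose of this paper is to prove the same for the Serre
constant, and to apply this to Galois cohomology and Kummer theory.

\subsection{Homotheties}
Our first result is the following.

\begin{ithm}\label{thm:homothety}
For every $d\geq1$ there is an integer $C(d)$ such that
\[ [\Z_p^\times : G_p\cap\Z_p^\times]\leq C(d) \]
for every elliptic curve over a number field of degree at most $d$ and every
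prime $p$.
\end{ithm}

The difficult case is that of a curve with a rational $p$-isogeny for a large
prime $p$. Over a fixed field, class field theory determines the isogeny
character up to a character of bounded order. When only the degree is fixed,
the class number is unbounded and this information is lost. We do not try to
bound $p$. Instead, we show that a shortage of scalars would force all primes
below a small power of $p$ into a small subgroup of $\F_p^\times$. Here is a
typical case.

\begin{iex}
Let $K$ be a cubic field in which $p$ is totally ramified, and let $\omega$ be
the mod $p$ cyclotomic character. Suppose that a semistable curve $E/K$ has a
$p$-isogeny whose character $\lambda$ is the fundamental character on inertia
at $p$. Then $\lambda^3/\omega$ is unramified at all finite places. If the mod
$p$ image contains exactly $k$ scalars, one finds that
$(\lambda^3/\omega)^{2k}=1$.

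Artin reciprocity and the Hasse bound show that $E$ has multiplicative
reduction at some place above each prime $q$ up to a fixed small power of $p$.
Evaluating $\lambda^3/\omega$ at that place gives $q^{24k}\equiv1\pmod p$. A
positive proportion of the integers below $p$ are products of such primes, so
$k\gg p$.
\end{iex}

\subsection{Cohomology and Kummer theory}
For an elliptic curve $E/K$, write $E_\tors=E(\overline K)_\tors$ and
$K_\infty=K(E_\tors)$, and put $G_E=\Gal(K_\infty/K)$.

\begin{ithm}\label{thm:cohomology}
For every $d\geq 1$ there is an integer $B(d)\geq1$ with the following
property. If $E$ is an elliptic curve over a number field of degree at most
$d$, and $M$ is any subquotient of the Galois module $E_\tors$, then $B(d)$
kills $H^1(G_E,M)$.
\end{ithm}

By inflation, $B(d)$ also kills $H^1(\Gal(K(E[n])/K),E[n])$ for every $n$.

Now let $P\in E(K)$ have infinite order, and choose points $P_n$ with
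$nP_n=P$. The \emph{Kummer map} of $P$ is the homomorphism
\[ \kappa_P\colon\Gal_{K_\infty}\longrightarrow TE=\varprojlim_n E[n],
\qquad \sigma\longmapsto(\sigma P_n-P_n)_n. \]
There is an evident obstruction to its surjectivity. If $\phi\colon E'\to E$ is
a $K$-isogeny and $P\in\phi(E'(K))+E(K)_\tors$, then $\kappa_P$ takes values in
$\phi(TE')$. Let $\delta(P)$ be the largest degree of such an isogeny. Up to a
bounded factor, this is the only obstruction.

\begin{ithm}\label{thm:kummer}
For every $d\geq1$ there is a constant $A(d)$ such that
\[ \delta(P)\leq[TE:\operatorname{im}\kappa_P]\leq A(d)\,\delta(P) \]
for every non-CM elliptic curve $E$ over a number field $K$ of degree at most
$d$ and every $P\in E(K)$ of infinite order. In particular, for all $n\geq1$,
\[ [K(E[n],P_n):K(E[n])]\geq \frac{n^2}{A(d)\,\delta(P)}. \]
\end{ithm}

\subsection{Discussion}
Theorem \ref{thm:homothety} contains Merel's theorem, but it is not a new proof
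of it: we use a result of Banwait and Derickx that rests on the formal
immersions of Merel and Parent \cite{Merel,Parent}. Our argument is effective
when $p$ is large in terms of $d$. For the remaining primes we quote a
consequence of Faltings's theorem, so the final constants are ineffective.

Theorem \ref{thm:homothety} treats one prime at a time. We do not prove a
uniform bound for the scalars in the adelic group $G_E$, which could be reduced
by entanglement between different primes. Theorems \ref{thm:cohomology} and
\ref{thm:kummer} are nevertheless adelic statements.

\subsection{Relation to earlier work}
The closest predecessor of Theorem \ref{thm:homothety} is due to David
\cite{David}. She proved that the mod $p$ image contains a subgroup of scalars
of index at most $12$ once $p$ exceeds a bound depending on the degree, class
number and discriminant of $K$. Our bound on the index is larger than $12$, but
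it depends only on the degree and it holds for the full $p$-adic image. For
general abelian varieties, the estimates of Zywina \cite{Zywina} and of
Galateau and Mart\'inez \cite{GM} involve the Faltings height. Uniformity
questions for homotheties were also studied in Eckstein's thesis
\cite{Eckstein}.

For $K=\Q$, uniform bounds for all three quantities considered here were
obtained by Lombardo and Tronto \cite{LT1,LT2}, using the detailed knowledge of
Galois images over $\Q$. Our passage from scalars to cohomology, and from there
to Kummer degrees, follows their plan, which goes back to Bashmakov and Ribet
\cite{Ribet}. Over any one field $K$, bounds depending on $K$ would follow from
a positive answer to Serre's uniformity question. Such an answer has recently
been derived from the weak Bombieri--Lang conjecture \cite{BL}. We use no input
of this kind.

Our treatment of isogeny characters uses the signatures of Momose
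\cite{Momose}. Banwait and Derickx \cite{BD} applied reciprocity to rational
primes in order to avoid the class number, and so bounded $p$ in terms of $d$
for many signatures. We use their idea in Lemma \ref{lem:mult}. Some of the
signatures that they leave open, including the one in the example above, have
to be handled here. The use of integers without large prime factors is
Vinogradov's classical device for bounding the least power non-residue.

\subsection{Outline}
Section \ref{sec:def} sets up notation and states the results that we quote. In
Section \ref{sec:inertia} we study inertia at $p$, and in Section
\ref{sec:reducible} we treat curves with a rational $p$-isogeny. The three
theorems are proved in Sections \ref{sec:pf1}, \ref{sec:pf2} and \ref{sec:pf3}.

\section{Definitions, conventions and notation}\label{sec:def}

For an elliptic curve $E/K$, we write $G_p\leq\GL_2(\Z_p)$ and
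$\overline G_p\leq\GL_2(\F_p)$ for the images of $\Gal_K$ acting on $T_pE$ and
$E[p]$. The $p$-adic cyclotomic character is $\chi$, and its reduction is
$\omega$. For a finite place $v$ of $K$, we denote by $e_v$, $f_v$ and $Nv$ its
ramification index, residue degree and norm over $\Q$, and by $\Frob_v$ an
arithmetic Frobenius element. Cohomology and homomorphisms of profinite groups
are continuous.

A quantity is \emph{bounded} if it is bounded in terms of $d$ alone, and $p$ is
\emph{large} if it exceeds a suitable constant depending only on $d$. If
$[K:\Q]\leq d$, then $\det G_p$ has index at most $d$ in $\Z_p^\times$, so it
contains $1+p\Z_p$ for large $p$.

\subsection{Known uniform results}

\begin{theorem}[{\cite{CT}, \cite[Theorem 2.3]{CP}}]\label{thm:CT}
Fix $d$ and a prime $p$. As $E$ ranges over the non-CM elliptic curves over
number fields of degree at most $d$, the index $[\GL_2(\Z_p):G_p]$ is bounded
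in terms of $d$ and $p$.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.5]{BC}}]\label{thm:CM}
Let $E/K$ have CM by an order $\mathcal O$ contained in $K$. Then the image of
$\Gal_K$ in $(\mathcal O\otimes\widehat\Z)^\times$ has index at most
$\#\mathcal O^\times\cdot[K:\Q]$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2(b) and \S2.2]{BD}}]\label{thm:BD}
Let $[K:\Q]=d$, and let $E/K$ have a rational $p$-isogeny with character
$\lambda$. If $\lambda^{12}$ or $(\omega/\lambda)^{12}$ is everywhere
unramified, then $p\leq(3^{12d}+1)^{2^d}$.
\end{theorem}

\subsection{Group theory}\label{sec:groups}
Let $p\geq5$. By \cite[\S2]{Serre72}, a subgroup of $\GL_2(\F_p)$ contains
$\SL_2(\F_p)$, or is reducible, or lies in the normalizer of a Cartan subgroup,
or has projective image $A_4$, $S_4$ or $A_5$. If the reduction of a closed
subgroup of $\GL_2(\Z_p)$ contains $\SL_2(\F_p)$, then its closed commutator
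subgroup is $\SL_2(\Z_p)$ \cite[Chapter IV, \S3.4, Lemma 3]{Serre68}.

We will repeatedly use the following standard consequence of the
Schur--Zassenhaus theorem.

\begin{lemma}\label{lem:coprime}
Let a finite group $T$ of order prime to $p$ act on pro-$p$ groups $H$ and
$H'$. A $T$-equivariant surjection $H\to H'$ restricts to a surjection on
$T$-fixed points.
\end{lemma}

\subsection{Small primes}

\begin{definition}[Small primes]
Put $\gamma=1/(2^{d+2}d)$. A prime $q$ is \emph{small} (relative to $p$) if
$5\leq q\leq p^\gamma$.
\end{definition}

A small prime satisfies
\begin{equation}\label{eq:small}
4q^d<p\qquad\text{and}\qquad(2q^d)^{2^d}<p.
\end{equation}

\begin{lemma}\label{lem:smooth}
There is a constant $C_0=C_0(d)$ such that, for large $p$, the closed subgroup
of $\Z_p^\times$ generated by the small primes contains $1+p\Z_p$ and has index
at most $C_0$.
\end{lemma}

\begin{proof}
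By Dickman's theorem \cite[Chapter III.5]{Tenenbaum}, there is $c=c(d)>0$ such
that for large $p$ at least $cp^2$ integers in $[1,p^2]$ have no prime factor
above $p^\gamma$. Choose $j$ with $2^{-j}+3^{-j}\leq c/2$. At least $cp^2/2$ of
these integers are divisible by neither $2^j$ nor $3^j$. Removing their factors
$2$ and $3$ leaves at least $cp^2/(2j^2)$ distinct products of small primes in
$[1,p^2]$. So the small primes generate a subgroup of $(\Z/p^2\Z)^\times$ of
index at most $C_0=2j^2/c$. For $p>C_0$ this subgroup contains the elements of
order $p$, and the lemma follows.
\end{proof}

\section{Inertia at \texorpdfstring{$p$}{p}}\label{sec:inertia}

In this section and the next, $K$ has degree $d$, the curve $E/K$ is
semistable, and $p$ is large.

Fix a place $v\mid p$ and write $e=e_v\leq d$. Let $F$ be the completion of the
maximal unramified extension of $K_v$, so that $I=\Gal_F$ is the inertia group
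at $v$. Normalize the valuation of $\overline F$ by $\val(p)=1$. If
$\beta\in\Q$ has denominator prime to $p$, then $I$ acts on the
$\overline\F_p$-line
\[ \mathfrak m_\beta=\{x:\val(x)\geq\beta\}/\{x:\val(x)>\beta\} \]
by a character whose order is the denominator of $e\beta$. For
$\beta=1/(e(p-1))$ this is the fundamental character
$\varepsilon_v\colon I\to\F_p^\times$. It has order $p-1$, and
$\omega|_I=\varepsilon_v^{e}$ \cite[\S\S1.7--1.8]{Serre72}.

If the reduction at $v$ is supersingular, then all $p$-power torsion lies in
the formal group. We write $x(Q)$ for the formal coordinate of such a point $Q$
and $[p](X)=\sum c_iX^i$ for multiplication by $p$.

\begin{lemma}\label{lem:local}
One of the following holds.
\begin{enumerate}
\item The reduction at $v$ is ordinary or multiplicative, and the $I$-module
$T_pE$ is an extension of $\Z_p$ by $\Z_p(1)$.
\item The reduction is supersingular, and $E[p]$ has exactly one $I$-stable
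line. Its character is $\varepsilon_v^a$ with $0<a<e$, and the image of $I$ in
$\overline G_p$ has order divisible by $p$.
\item The reduction is supersingular, and $p\mid c_i$ for all $i<p^2$. The
image of $I$ in $\overline G_p$ is a subgroup of index at most $e$ in a
non-split Cartan subgroup, and it stabilizes no line.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is standard, so assume that the reduction is supersingular. Then
$c_1=p$ and $c_{p^2}$ is a unit. Moreover $c_i\in(p)$ for $i<p$, and
$c_i\in(p,c_p)$ for $i<p^2$ \cite[\S3.6]{Katz}. Put
$\alpha=\min(1,\val(c_p))$, a positive multiple of $1/e$.

If $\alpha<1$, then $\alpha\leq1-1/e<p/(p+1)$. The Newton polygon of $[p]$
therefore has vertices $(1,1)$, $(p,\alpha)$ and $(p^2,0)$. The $p-1$ points of
valuation $(1-\alpha)/(p-1)$ are the nonzero points of a stable line, with
character $\varepsilon_v^{e(1-\alpha)}$. The other nonzero points have
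valuation $\alpha/(p^2-p)$. Each of them generates an extension of $F$ of degree
divisible by $p$, and so lies on no stable line. This is (2).

If $\alpha=1$, then all nonzero points of $E[p]$ have valuation
$\beta=1/(p^2-1)$, and $x$ embeds $E[p]$ equivariantly in $\mathfrak m_\beta$.
The character of $\mathfrak m_\beta$ has image of index $\gcd(e,p^2-1)$ in
$\F_{p^2}^\times$. This image is not contained in $\F_p^\times$, which gives
(3).
\end{proof}

In the last case, inertia alone supplies enough scalars.

\begin{proposition}\label{prop:supersingular}
In case (3) of Lemma \ref{lem:local}, the image of $I$ in $G_p$ contains
$1+p\Z_p$.
\end{proposition}

\begin{proof}
Let $F_n=F(E[p^n])$ and $V=\Gal(F_2/F_1)$. We regard $V$ as a subgroup of
$\End(E[p])$ via $1+pX\mapsto X$. The extension $F_1/F$ is cyclic and tame. The
absolute ramification index $e_1$ of $F_1$ is prime to $p$, and it equals
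$m(p^2-1)$ for some integer $m$.

We first compute some ramification breaks. Let $L/F_1$ be a Galois
$p$-extension with normalized valuation $v_L$ and uniformizer $\varpi$, and let
$\sigma\in\Gal(L/F_1)$. If $v_L(z)$ is prime to $p$, then
\begin{equation}\label{eq:break}
v_L(\sigma\varpi/\varpi-1)=v_L(\sigma z/z-1).
\end{equation}
Indeed, $z=u\varpi^{v_L(z)}$ for a unit $u$, and $\sigma\varpi-\varpi$ divides
$\sigma u-u$.

Let $Q$ have order $p^2$ and take $L=F_1(Q)$. The Newton polygon of
$[p](X)-x(pQ)$ gives $\val(x(Q))=1/(p^2(p^2-1))$. Hence $L/F_1$ is Galois of
degree $p^2$, and $v_L(x(Q))=m$. For $\sigma\neq1$ we have
\[ v_L(\sigma x(Q)-x(Q))=v_L(x(\sigma Q-Q))=p^2m. \]
By \eqref{eq:break}, the extension $L/F_1$ has the single break
$p^2m-m=e_1$, in both the lower and the upper numbering. The same computation
with $z=\zeta_{p^2}-1$ shows that $F_1(\zeta_{p^2})/F_1$ has degree $p$ and
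break $e_1$.

The field $F_2$ is the compositum of the fields $F_1(Q)$, and the upper
numbering is compatible with quotients. So $W=V^{e_1}$ is the last nontrivial
ramification group of $V$, and hence of $\Gal(F_2/F)$. It has order at least
$p^2$. It also moves $\zeta_{p^2}$, so it contains an endomorphism of nonzero
trace.

Let $t$ generate $\Gal(F_1/F)$. By \cite[Chapter IV, Propositions 7 and
9]{SerreLocal}, the group $W$ embeds in $\overline\F_p$ in such a way that
conjugation by $t$ becomes multiplication by a constant. Thus $t$ fixes either
all of $W$ or only $0$. Averaging an element of nonzero trace over
$\langle t\rangle$ gives a nonzero fixed element, so $t$ commutes with $W$.
Therefore $W\subset\F_p[t]\simeq\F_{p^2}$, and equality holds by counting.

Let $H$ be the image of $I$ in $G_p$, and let $H_1$ be the kernel of reduction
on $H$. Lift $t$ to an element $\tau\in H$ of order prime to $p$. The
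centralizer of $\tau$ in $M_2(\Z_p)$ is the unramified quadratic ring
$R=\Z_p[\tau]$. By Lemma \ref{lem:coprime} applied to $H_1\to V$, the closed
subgroup $H_1\cap R$ of $1+pR$ surjects onto $W=(1+pR)/(1+p^2R)$. This is the
Frattini quotient of $1+pR$, so $H_1\supset1+pR\supset1+p\Z_p$.
\end{proof}

\section{Curves with a rational isogeny}\label{sec:reducible}

Assume now that $\overline G_p$ is reducible. Let $\lambda$ be the character of
a stable line, and put $\lambda'=\omega/\lambda$ and
$\theta=\lambda/\lambda'$. Since $E$ is semistable, these characters are
unramified at all finite places not above $p$. By Theorem \ref{thm:BD},
\begin{equation}\label{eq:ramified}
\text{each of $\lambda$ and $\lambda'$ is ramified at some place above $p$.}
\end{equation}
At a place $w\nmid p$ of multiplicative reduction, the Tate uniformization
gives
\begin{equation}\label{eq:tate}
\theta(\Frob_w)=Nw^{\pm1}.
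\end{equation}

\begin{definition}[Signature]
For $v\mid p$, Lemma \ref{lem:local} gives an integer $a_v$ with
$0\leq a_v\leq e_v$ such that $\lambda=\varepsilon_v^{a_v}$ on inertia at $v$.
We put $a=\sum_{v\mid p}f_va_v$, so that $0\leq a\leq d$.
\end{definition}

\subsection{Scalars modulo \texorpdfstring{$p$}{p}}

\begin{lemma}\label{lem:mult}
If $a\neq d/2$, then above every small prime there is a place where $E$ has
multiplicative reduction.
\end{lemma}

\begin{proof}
Let $q$ be small. Under local class field theory, $\varepsilon_v$ sends a unit
to the inverse of the norm to $\F_p$ of its residue
\cite[\S1.5]{Serre72}. Artin reciprocity, applied to $\lambda$ and the totally
positive element $q\in K$, therefore gives
\[ \prod_{w\mid q}\lambda(\Frob_w)^{e_w}=q^a\quad\text{in }\F_p^\times. \]
Suppose that $E$ has good reduction at every $w\mid q$. Fix a prime
$\mathfrak P$ of $\overline\Q$ above $p$. For each $w$, choose a Frobenius
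eigenvalue $\pi_w$ congruent to $\lambda(\Frob_w)$ modulo $\mathfrak P$. The
algebraic integer $\pi=\prod_w\pi_w^{e_w}$ has degree at most $2^d$, and all of
its conjugates have absolute value $q^{d/2}$. So $\pi-q^a$ is a nonzero element
of $\mathfrak P$. Taking its norm gives $p\leq(2q^d)^{2^d}$, contrary to
\eqref{eq:small}.
\end{proof}

\begin{proposition}\label{prop:tame}
The group $\overline G_p\cap\F_p^\times$ has bounded index in $\F_p^\times$.
\end{proposition}

\begin{proof}
Let $k$ be the order of $\omega(\ker\theta)$, and put $r=(p-1)/k$. If
$\sigma\in\ker\theta$, then $\sigma^p$ acts on $E[p]$ as the scalar
$\lambda(\sigma)$, whose square is $\omega(\sigma)$. So $\overline G_p$
contains at least $k$ scalars, and it suffices to bound $r$.

The character $\omega^k$ is trivial on $\ker\theta$. Since $\F_p^\times$ is
cyclic, there is an integer $m$ with
\begin{equation}\label{eq:relation}
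\omega^k=\theta^m.
\end{equation}
For $v\mid p$ put $s_v=2a_v-e_v$, so that $|s_v|\leq e_v$. Restricting
\eqref{eq:relation} to inertia at $v$ gives
\begin{equation}\label{eq:inertia}
e_vk\equiv s_vm\pmod{p-1}.
\end{equation}
If some $s_v$ vanishes, then $r\mid e_v$. If $s_v/e_v\neq s_{v'}/e_{v'}$ for two
places above $p$, then $r$ divides the nonzero integer
$e_vs_{v'}-e_{v'}s_v$, so $r\leq2d^2$. We may therefore assume that all the
ratios $s_v/e_v$ are equal to one number $s\neq0$. Then
$a=d(1+s)/2\neq d/2$. Also $s\neq\pm1$, by \eqref{eq:ramified}.

Fix $v\mid p$, and let $q$ be a small prime. Lemma \ref{lem:mult} gives a place
$w\mid q$ of multiplicative reduction. By \eqref{eq:tate} and
\eqref{eq:relation}, we have $q^{f_w(k-\eta m)}=1$ in $\F_p^\times$ for some
$\eta=\pm1$. Raising this to the power $s_v$ and using \eqref{eq:inertia}, we
obtain
\[ q^{kf_w(s_v-\eta e_v)}=1. \]
The integer $f_w(s_v-\eta e_v)$ is nonzero and has absolute value at most
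$2d^2$, so it divides $n_0=(2d^2)!$. Thus every small prime lies in the
subgroup of $\F_p^\times$ killed by $kn_0$, which has order at most $kn_0$.
Lemma \ref{lem:smooth} now gives $kn_0\geq(p-1)/C_0$, that is,
$r\leq n_0C_0$.
\end{proof}

\subsection{Scalars congruent to \texorpdfstring{$1$}{1}}

\begin{proposition}\label{prop:wild}
The group $G_p$ contains $1+p\Z_p$.
\end{proposition}

\begin{proof}
First suppose that $\theta^2=1$. Let $w$ be a place above a small prime $q$. By
\eqref{eq:small} we have $Nw\not\equiv\pm1\pmod p$, so \eqref{eq:tate} shows
that $E$ has good reduction at $w$. Let $t_w$ be the trace of Frobenius. Since
$\lambda(\Frob_w)=\pm\lambda'(\Frob_w)$, the prime $p$ divides $t_w$ or
$t_w^2-4Nw$. Both integers have absolute value at most $4Nw<p$, so one of them
is zero. In either case the fourth power of the Frobenius endomorphism is
multiplication by $Nw^2$. Hence $G_p$ contains the scalar $q^{2\cdot d!}$ for
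every small prime $q$. As $p\nmid2\cdot d!$, Lemma \ref{lem:smooth} finishes
this case.

Now suppose that $\theta^2\neq1$. The kernel $H$ of $(\lambda,\lambda')$ on
$G_p$ is a pro-$p$ group. By Schur--Zassenhaus, $G_p=H\rtimes T$ with $T$
abelian of exponent dividing $p-1$. Choose a basis of $T_pE$ in which $T$ is
diagonal. As $\theta$ is nontrivial on $T$, the group $D$ of $T$-fixed points of
$H$ consists of the diagonal matrices in $H$. Let $\overline D\subset\F_p^2$ be
the image of $D$ under
\[ \diag(1+px,1+py)\longmapsto(x,y). \]
If $\overline D=\F_p^2$, then $D=(1+p\Z_p)^2$ and we are done. So assume
otherwise. Lemma \ref{lem:coprime}, applied to the surjection
$\det\colon H\to1+p\Z_p$, shows that $\overline D$ contains a vector with
$x+y\neq0$. Therefore
\begin{equation}\label{eq:line}
\text{$\overline D$ is a line that does not contain $(1,-1)$.}
\end{equation}

Let $\mathfrak b$ and $\mathfrak c$ be the ideals of $\Z_p$ generated by the
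upper right and the lower left entries of the elements of $H$. The elements of
$G_p=HT$ generate the same ideals. A Galois-stable line in $E[p]$ is stable
under $T$, so it is a coordinate axis. Hence
$\mathfrak b\mathfrak c\subset p\Z_p$. We derive a contradiction in each of two
cases.

\smallskip
\emph{Case 1: $\mathfrak b\mathfrak c=p\Z_p$.} After reordering the basis,
$\mathfrak b=\Z_p$ and $\mathfrak c=p\Z_p$. Then $H\subset1+J$, where
\[ J=\begin{pmatrix}p\Z_p&\Z_p\\p\Z_p&p\Z_p\end{pmatrix}. \]
The quotient $J/J^2$ has the basis
$X=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$,
$Y=\left(\begin{smallmatrix}0&0\\p&0\end{smallmatrix}\right)$. The group $T$
acts on these two vectors by the distinct characters $\theta^{\pm1}$. The image
of the homomorphism $H\to J/J^2$, $g\mapsto g-1$, is $T$-stable, and neither
coordinate vanishes on it. So this homomorphism is onto. The commutator of
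preimages of $X$ and $Y$ is congruent modulo $J^3$ to
\[ 1+XY-YX=\diag(1+p,1-p). \]
The quotient $J^2/J^3$ is represented by the matrices $\diag(px,py)$, so $T$
acts trivially on it. Applying Lemma \ref{lem:coprime} to $H\cap(1+J^2)$ and
its image in $J^2/J^3$, we get $(1,-1)\in\overline D$. This contradicts
\eqref{eq:line}.

\smallskip
\emph{Case 2: $\mathfrak b\mathfrak c\subset p^2\Z_p$.} The two diagonal
entries modulo $p^2$ are now characters
$\mu,\mu'\colon G_p\to(\Z/p^2\Z)^\times$, which we order so that they lift
$\lambda,\lambda'$. By Lemma \ref{lem:coprime}, the image of $H$ under
$(\mu,\mu')$ is identified with $\overline D$.

Multiplying one basis vector by $p$ if necessary, we obtain a $G_p$-stable
lattice on which all off-diagonal entries are divisible by $p$. This lattice is
the Tate module of a $K$-isogenous curve whose $p$-torsion has two stable
lines. By Lemma \ref{lem:local}, that curve has ordinary or multiplicative
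reduction at every $v\mid p$, and hence so does $E$.

Let $I$ be the inertia group at a place $v\mid p$. On $I$, one of
$\lambda,\lambda'$ is $\omega$ and the other is trivial. Say $\lambda'$ is
trivial. For $\sigma\in I$, comparing characteristic polynomials gives
\[ (Z-\mu(\sigma))(Z-\mu'(\sigma))\equiv(Z-\chi(\sigma))(Z-1)\pmod{p^2}. \]
If $\omega(\sigma)\neq1$, then the roots are distinct modulo $p$, so
$\mu(\sigma)=\chi(\sigma)$ and $\mu'(\sigma)=1$. Such elements generate $I$, so
these equalities hold on all of $I$. Since $p>e_v$, some $\sigma\in I$ has
$\chi(\sigma)=1+p$. Its image lies in $H$ and shows that
$(1,0)\in\overline D$. Symmetrically, if $\lambda$ is trivial on $I$, then
$(0,1)\in\overline D$.

As $\overline D$ is a line, the same alternative occurs at every $v\mid p$. So
one of $\lambda,\lambda'$ is unramified at all places above $p$, contradicting
\eqref{eq:ramified}.
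\end{proof}

\section{Proof of Theorem \ref{thm:homothety}}\label{sec:pf1}

Extending $K$ can only shrink $G_p$, so we are free to make extensions of
bounded degree. If $E$ has CM, we adjoin the CM field and apply Theorem
\ref{thm:CM}. If $E$ has no CM, Theorem \ref{thm:CT} handles the primes below
any bound depending only on $d$. We may therefore assume that $p$ is large.

After adjoining $E[15]$ to $K$, the curve is semistable. By \S\ref{sec:groups},
after a further extension of degree at most $60$ there are three possibilities:
$\overline G_p$ contains $\SL_2(\F_p)$, or lies in a non-split Cartan subgroup,
or is reducible.

In the first case $G_p\supset\SL_2(\Z_p)$. It therefore contains every scalar
$t$ with $t^2\in\det G_p$, and these form a subgroup of index at most $d$.

For the other two cases, note that if $g\in G_p$ reduces to a scalar, then
$g^{p^n}$ converges to the Teichm\"uller lift of that scalar. So it is enough
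to show that $\overline G_p\cap\F_p^\times$ has bounded index in $\F_p^\times$
and that $G_p\supset1+p\Z_p$. In the reducible case these are Propositions
\ref{prop:tame} and \ref{prop:wild}.

A non-split Cartan subgroup has order prime to $p$, and none of its elements
has two distinct eigenvalues in $\F_p$. So in the remaining case every place
above $p$ falls under Lemma \ref{lem:local}(3). That lemma shows that
$\overline G_p\cap\F_p^\times$ has index at most $d$, and Proposition
\ref{prop:supersingular} gives $G_p\supset1+p\Z_p$. \qed

\section{Proof of Theorem \ref{thm:cohomology}}\label{sec:pf2}

We regard $G_E$ as a subgroup of $\prod_\ell G_\ell$. Fix a prime $p$, and let
$N$ be the kernel of $G_E\to G_p$. The next lemma limits the effect of
entanglement between $p$ and the other primes.

\begin{lemma}\label{lem:entanglement}
Let $f$ be a homomorphism from $N$ to a discrete abelian $p$-group. Then
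\[ 2f([\sigma^{120},\nu^{120}])=0
\qquad\text{for all $\sigma\in G_E$ and $\nu\in N$.} \]
\end{lemma}

\begin{proof}
For each $\ell$ we choose an open normal subgroup $G_\ell^0$ of $G_\ell$ as
follows. For $\ell\leq3$, take the kernel of reduction. For $\ell\geq5$, use the
list in \S\ref{sec:groups}: take $G_\ell$ in the first two cases, the preimage
of the Cartan subgroup in the third, and the preimage of the scalars in the
fourth. Then $G_\ell/G_\ell^0$ has exponent dividing $120$. The closed
commutator subgroup $\Delta_\ell$ of $G_\ell^0$ is either pro-$\ell$, or equal
to $\SL_2(\Z_\ell)$ with $\ell\geq5$. Put $Z_\ell=1$ in the first case and
$Z_\ell=\{\pm1\}$ in the second.

The commutator in the statement lies in $N'=N\cap\prod_{\ell\neq p}\Delta_\ell$,
a normal subgroup of $G_E$. Let $N''$ be the image of $N'$ in
$\prod_{\ell\neq p}\Delta_\ell/Z_\ell$. We claim that $N''$ has no quotient of
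order $p$. Such a quotient would factor through the projection to finitely many
coordinates. Filter this projection by the successive kernels of the
coordinates. Since $G_E$ surjects onto each $G_\ell$, each graded piece is a
closed normal subgroup of some $\Delta_\ell/Z_\ell$. It is therefore either
pro-$\ell$ or an extension of the simple group $\PSL_2(\F_\ell)$ by a
pro-$\ell$ group. No such group has a quotient of order $p$, which proves the
claim.

It follows that $f(N')=f(N'\cap\prod_{\ell\neq p} Z_\ell)$, and this group is
killed by $2$.
\end{proof}

Let $c=C(d)!$, and define
\[ B(d)=240\,(2^{120c}-1)^2(3^{120c}-1)^2. \]
The module $M$ is the direct sum of its primary parts, so we may assume that it
is $p$-primary. Put $t=2^c$ if $p$ is odd and $t=3^c$ if $p=2$. By Theorem
\ref{thm:homothety}, some $\sigma\in G_E$ acts on $T_pE$, and hence on $M$, as
the scalar $t$. Consider the inflation--restriction sequence
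\[ 0\longrightarrow H^1(G_p,M)\longrightarrow H^1(G_E,M)
\longrightarrow\Hom(N,M)^{G_E}. \]
The element $t$ is central in $G_p$, so $t-1$ kills $H^1(G_p,M)$ by Sah's
lemma. If $f\colon N\to M$ is equivariant and $\nu\in N$, then
\[ f([\sigma^{120},\nu^{120}])=120\,(t^{120}-1)f(\nu). \]
So Lemma \ref{lem:entanglement} gives $240(t^{120}-1)f=0$. Thus $H^1(G_E,M)$ is
killed by $240(t-1)(t^{120}-1)$, which divides $B(d)$. \qed

\section{Proof of Theorem \ref{thm:kummer}}\label{sec:pf3}

We first reduce to the case $\delta(P)=1$. Suppose that $P-\phi(P')$ is
torsion, with $\phi\colon E'\to E$ a $K$-isogeny and $P'\in E'(K)$. Then
$\hat h(P)=\deg(\phi)\,\hat h(P')$. There are finitely many possibilities for
$E'$ up to $K$-isomorphism, and on each the canonical height of a non-torsion
$K$-point is bounded away from zero. So $\delta(P)$ is finite.

Choose $\phi$ of degree $\delta(P)$. Maximality gives $\delta(P')=1$. The
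curves $E$ and $E'$ have the same field $K_\infty$, and
$\kappa_P=\phi\circ\kappa_{P'}$. Hence
\[ [TE:\operatorname{im}\kappa_P]
=\delta(P)\,[TE':\operatorname{im}\kappa_{P'}]. \]
It remains to bound the index when $\delta(P)=1$, which we now assume.

The image $U$ of $\kappa_P$ is a closed Galois-stable subgroup of $TE$, so it is
a product of stable $\Z_p$-submodules $U_p\subset T_pE$. Let $\Lambda$ be an
open Galois-stable subgroup with $U\subset\Lambda\subset TE$. There is a
$K$-isogeny $\phi\colon E'\to E$ with $\phi(TE')=\Lambda$ and kernel
$TE/\Lambda$, and it gives an injection
\[ E(K)/\phi(E'(K))\hookrightarrow H^1(\Gal_K,TE/\Lambda). \]
The class of $P$ restricts on $\Gal_{K_\infty}$ to $\kappa_P$ modulo $\Lambda$,
which is zero. So this class is inflated from $H^1(G_E,TE/\Lambda)$. Writing
$B=B(d)$, we conclude from Theorem \ref{thm:cohomology} that
\begin{equation}\label{eq:divisible}
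BP\in\phi(E'(K)).
\end{equation}

Suppose that $p\nmid B$, and take $\Lambda=U+pTE$. Then $p$ kills
$E(K)/\phi(E'(K))$, so \eqref{eq:divisible} gives $P\in\phi(E'(K))$. Since
$\delta(P)=1$, we have $\Lambda=TE$. Nakayama's lemma then gives $U_p=T_pE$.

Suppose that $p^j$ exactly divides $B$, with $j\geq1$. If $U$ were contained in
$p^{j+1}TE$, then \eqref{eq:divisible} would give $BP\in p^{j+1}E(K)$. This
would force $P\in pE(K)+E(K)_\tors$, contrary to $\delta(P)=1$. So $U_p$
contains a vector $u\notin p^{j+1}T_pE$. As $p$ is bounded, Theorem
\ref{thm:CT} gives a bounded integer $b\geq1$ with
$G_p\supset1+p^bM_2(\Z_p)$. Therefore
\[ U_p\supset p^bM_2(\Z_p)\,u\supset p^{b+j}T_pE. \]

Multiplying over the primes dividing $B$ bounds $[TE:U]$ in terms of $d$. For
the last assertion of the theorem, observe that for any $P$ the group
$\Gal(K(E[n],P_n)/K(E[n]))$, viewed as a subgroup of $E[n]$, contains the
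reduction of $\operatorname{im}\kappa_P$ modulo $n$. \qed

\end{document}
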